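\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\makeatletter
\def\blfootnote{\xdef\@thefnmark{}\@footnotetext}
\makeatother

\begin{document}

\title{\bf The asymptotically best constant in the multivariate Berry--Esseen inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\blfootnote{{\em Mathematics Subject Classification.} Primary 60F05, Secondary 52A20, 60E15}
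\blfootnote{{\em Key words and phrases.} Berry--Esseen Inequality, Convex Sets, Stein's Method, Zero Bias Transformation}

\begin{abstract}
We determine the asymptotically best constant in the central limit theorem over convex sets. For a standardized sum of independent random vectors with Lyapunov ratio $L$, the error of the normal approximation is at most $\sqrt{2/\pi}\,L+CL^{1+1/800}$, where $C$ is an absolute constant. The coefficient $\sqrt{2/\pi}$ is optimal in every dimension, and the dimension may grow arbitrarily as $L\to0$.
\end{abstract}

\section{Introduction}
The accuracy of the normal approximation on convex sets is one of the classical topics of multivariate probability. Let $X_1,\dots,X_n$ be independent, centred random vectors in $\R^d$ whose sum $S$ has the identity $I$ as covariance matrix, and let $\gamma$ be the standard normal law. The quantities to be compared are
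\begin{equation}\label{def}
\Delta(S)=\sup_A\big|\Prob(S\in A)-\gamma(A)\big|\qquad\text{and}\qquad L=\sum_{i=1}^n\E|X_i|^3,
\end{equation}
where $A$ runs through the convex Borel sets. Bounds $\Delta(S)\le c(d)L$ go back to \cite{Saz,Nag,Got}, and $c(d)$ of order $d^{1/4}$ was reached in \cite{Ben03,Ben05,Rai}. Very recently the dependence on $d$ was removed. Ling \cite{Ling} obtained the constant $980$, and Zhilova \cite{Zhi} lowered it to $49.7$. Kolmogorov \cite{Kol} asked, for distribution functions on the line, which constant is best in the limit $L\to0$. Esseen \cite{Ess} found the value $(3+\sqrt{10})/(6\sqrt{2\pi})$ for independent, identically distributed (iid.) summands with a fixed law, and Chistyakov \cite{Chi} proved it for arbitrary independent summands; see \cite{HC} for recent progress in the iid.\ case. For intervals and a fixed law on the line, Dinev and Mattner \cite{DM} found the value $\sqrt{2/\pi}$. To our knowledge, Kolmogorov's problem for convex sets has remained open in every dimension $d\ge2$. We show that its answer is $\sqrt{2/\pi}$ for all $d$, and that the convergence is uniform in $d$.

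Two effects contribute to the error at first order, the skewness of the summands and their possible lattice structure. Adding separate bounds for them does not give the right constant, so we need a description of the summands in which both can be measured. It is provided by Stein's characterization \cite{Ste}, in the form that the centred normal laws are the fixed points of the zero bias transformation of \cite{GR}. We use the following vector version of the construction given there.

\begin{proposition}\label{zb}
Let $X$ be centred with $\E|X|^2<\infty$, let $X'$ be an independent copy, and put $V=(X-X')/2$ and $W=(X+X')/2$. If $\upsilon$ is independent and uniform on $[-1,1]$ and $f$ has a bounded continuous second derivative, then
\[
\Cov X=2\,\E\,VV^\top\qquad\text{and}\qquad \E\,X\cdot\nabla f(X)=2\,\E\,D^2f(W+\upsilon V)[V,V].
\]
\end{proposition}

Indeed, $\E\,X\cdot\nabla f(X)=\E\,V\cdot(\nabla f(X)-\nabla f(X'))$ by symmetry. For $d=1$, the law of $W+\upsilon V$, weighted by $V^2$, is the zero bias law of $X$. In our proof the midpoint $W$ carries the skewness and the half difference $V$ carries the lattice effect. A Pythagorean inequality for convex sets shows that the two contributions combine to at most $2\sqrt{2/\pi}\,|V|^2(|V|^2+|W|^2)^{1/2}$, and the mean of this expression is at most $\sqrt{2/\pi}\,\E|X|^3$.

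Section \ref{main} contains the main result and the notation. In section \ref{small} we reduce the problem to a subspace of dimension $O(L^{-0.01})$, and section \ref{geom} provides two lemmas on convex sets. The lattice term and the skewness term are estimated in sections \ref{lattice} and \ref{skew}, and they are combined in section \ref{final}. We close with some open questions.

\section{The main result}\label{main}

\begin{theorem}\label{thm}
There is an absolute constant $C$ such that, for all $n$ and $d$ and all independent, centred random vectors $X_1,\dots,X_n$ in $\R^d$ with $\sum_i\Cov X_i=I$,
\[
\Delta(S)\le\sqrt{\frac2\pi}\;L+C\,L^{1+1/800}.
\]
\end{theorem}

\begin{corollary}\label{cor}
For every $d\ge1$,
\[
\lim_{\ell\downarrow0}\ \sup\Big\{\frac{\Delta(S)}{L}:\ L\le\ell\Big\}=\sqrt{\frac2\pi},
\]
where the supremum extends over all $n$ and all summands in $\R^d$ as above. The same holds if it extends over all $d$ as well.
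\end{corollary}

Throughout, $C$ denotes absolute constants which may change from line to line, $Z\sim\gamma$, and $\varphi$ is the univariate standard normal density. We only use that $\sum_i\E|X_i|^3\le L$. As $\Delta(S)\le1$, we may assume that $L$ is smaller than a suitable absolute constant.

Three further reductions will be used. First, by inner regularity, it suffices to consider compact convex sets. Second, we may assume that each $X_i$ takes finitely many values. For this, replace $X_i$ by conditional expectations on finite $\sigma$-fields which converge in $L^3$, standardize the sum, and note that $\Delta$ is lower semicontinuous under weak convergence. Third, a normal summand can be split into many iid.\ pieces, so it need not be counted in $L$.

For a subspace $F$ with closed unit ball $\Ball_F$, we write $A\ominus r\Ball_F=\{x:x+r\Ball_F\subset A\}$. If $A$ is convex and $\dim F=m$, Ball's bound on the Gaussian perimeter (\cite{Bal}, see also \cite{Rai}), applied to the sections of $A$ parallel to $F$, gives
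\begin{equation}\label{ball}
\gamma\big((A+r\Ball_F)\setminus(A\ominus r\Ball_F)\big)\le Cm^{1/4}r .
\end{equation}
We also use two elementary facts.
\begin{itemize}
\item[(G1)] If $\Gamma,\Gamma'\ge I/4$, the Hellinger and total variation distances between $\mathcal N(y,\Gamma)$ and $\mathcal N(0,\Gamma')$ are at most $C(|y|+\norm{\Gamma-\Gamma'}_{HS})$.
\item[(G2)] If $|g|\le1$, the $j$-th derivative of $y\mapsto\E g(y+\sqrt sZ)$ has operator norm at most $\sqrt{j!}\,s^{-j/2}$.
\end{itemize}
The third moment enters through the following preliminary lemma.

\begin{lemma}\label{mom}
With $V,W$ as in Proposition \ref{zb} and $M=(|V|^2+|W|^2)^{1/2}$, we have $2\,\E|V|^2M\le\E|X|^3$.
\end{lemma}
\begin{proof}
Put $a=|X|$, $b=|X'|$ and $h=|X-X'|\le a+b$. As $X$ and $X'$ are independent and centred,
\[
\E|X|^3=\tfrac12\,\E(X-X')\cdot(aX-bX')=\tfrac14\,\E(a+b)\big(h^2+(a-b)^2\big).
\]
On the other hand, $2|V|^2M=\frac{h^2}4\big((a+b)^2+(a-b)^2\big)^{1/2}\le\frac14(a+b)\big(h^2+(a-b)^2\big)$.
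\end{proof}

\section{Replacing small values by a normal vector}\label{small}
For $r\ge0$, let $\mathcal F_i(r)$ be generated by $X_i\one\{|X_i|>r\}$, and put
\[
X_i(r)=\E[X_i\mid\mathcal F_i(r)],\qquad U(r)=\sum_iX_i(r),\qquad H(r)=\Cov U(r)\le I .
\]
Let $S(r)$ be the sum of $U(r)$ and an independent $\mathcal N(0,I-H(r))$ vector, so that $S(0)=S$. We have $X_i(r)=X_i$ on $\{|X_i|>r\}$, and on the complement $X_i(r)$ is a constant of norm at most $r$. Since $X_i$ is centred, each of the two events contributes at most $\E|X_i|^3/r$ to $\E|X_i(r)|^2$. Together with Jensen's inequality, this gives
\begin{equation}\label{trace}
\tr H(r)\le 2L/r,\qquad\sum_i\E|X_i(r)|^3\le L .
\end{equation}
Using such trace bounds scale by scale together with \eqref{ball} is an idea of \cite{Ling}. To gain a power of $L$ from it, we use couplings, in the spirit of \cite{Zha}. The proof of the next lemma adapts the Hermite expansion of \cite{Bon}, see also \cite{FK}.

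\begin{lemma}\label{coup}
Let $0\le r'<r\le1/4$, $K\ge\max\{1,\tr H(r')\}$ and $\varpi=r\sqrt K\log(1/r)$. Let $F$ be spanned by the eigenvectors of $H(r')$ with eigenvalues above $1/2$, so that $\dim F\le2K$. For each $\lambda>0$ there is a coupling with
\[
\Prob\big(S(r')-S(r)\notin\lambda\varpi\,\Ball_F\big)\le C(\lambda^{-2000}+\varpi).
\]
\end{lemma}
\begin{proof}
Put $p=2000$, $H=H(r')$, $\Gamma=I-H$, $b_i=X_i(r')-X_i(r)$ and $\Sigma=\sum_i\Cov b_i=H-H(r)$. For $s\in[0,1]$, let $\kappa=\sqrt{1-s}$ and, with $Z$ independent of the summands,
\[
N_s=\tfrac12\Gamma+r^2H+s\Sigma,\qquad\Xi_s=U(r)+\kappa\sum_ib_i+N_s^{1/2}Z,\qquad\Theta_s=N_s^{-1/2}\Sigma N_s^{-1/2}.
\]
Then $N_s\ge r^2I$ and $N_s\ge(s+r^2)\Sigma$. Moreover, $\tr\Sigma(N_0+s\Sigma)^{-1}$ increases with $\Sigma\le H$, and $N_0+sH\ge(s+r^2)I/3$. Hence
\begin{equation}\label{theta}
\tr\Theta_s\le\frac{3K}{s+r^2},\qquad\norm{\Theta_s}_{HS}^2\le\frac{3K}{(s+r^2)^2}.
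\end{equation}

Let $b_i'$ be a conditionally independent copy of $b_i$ given $\mathcal F_i(r)$, and put $D_i=b_i'-b_i$ and $h_i=N_s^{-1/2}D_i$. We have $|D_i|\le2r$, $|h_i|\le2$ and $\sum_i\E D_iD_i^\top=2\Sigma$. Write $e(h)=\exp(h\cdot Z-|h|^2/2)=\sum_{j\ge0}e_j(h)$, where $e_j(h)$ lies in the $j$-th Hermite chaos and $\E\,e_j(h)e_j(\tilde h)=(h\cdot\tilde h)^j/j!$. For smooth $f$ with compact support, exchangeability and a shift of $Z$ give
\[
\E\,b_i\cdot\nabla f(\Xi_s)=\tfrac12\E\,D_i\cdot\big(\nabla f(\Xi_s+\kappa D_i)-\nabla f(\Xi_s)\big)=\tfrac12\E\,D_i\cdot\nabla f(\Xi_s)\,\big(e(\kappa h_i)-1\big).
\]
Stein's identity for $Z$ gives $\E\langle\Sigma,D^2f(\Xi_s)\rangle=\E\,\nabla f(\Xi_s)\cdot\Sigma N_s^{-1/2}Z$. Let $\E_X$ denote expectation with $Z$ held fixed, and let $\theta_i=\kappa^{-1}D_i(e(\kappa h_i)-1)$. As $\sum_i\E_X[D_ie_1(h_i)]=2\Sigma N_s^{-1/2}Z$, we obtain $\frac{d}{ds}\E f(\Xi_s)=\E\,\nabla f(\Xi_s)\cdot v_s$ with
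\[
-4v_s=\sum_i(\theta_i-\E_X\theta_i)+\sum_{j\ge2}\kappa^{j-1}J_j,\qquad J_j=\sum_i\E_X[D_ie_j(h_i)] .
\]

To the first sum we apply the Marcinkiewicz--Zygmund inequality in Hilbert space given $Z$, then Minkowski's inequality in $Z$ with $\norm{e(h)-1}_p\le C|h|$ for $|h|\le2$, and then Rosenthal's inequality. Its $L^p$ norm is therefore at most
\[
Cr\,\Big\lVert\sum_i|h_i|^2\Big\rVert_{p/2}^{1/2}\le Cr(1+\tr\Theta_s)^{1/2}.
\]
For the second sum, denoting independent copies by a tilde, we have
\[
\E|J_j|^2\le\frac{4r^2\,4^{j-2}}{j!}\sum_{i,l}\E(h_i\cdot\tilde h_l)^2=\frac{4^jr^2}{j!}\norm{\Theta_s}_{HS}^2,
\]
and $\norm{J_j}_p\le p^{j/2}\norm{J_j}_2$ by hypercontractivity. With \eqref{theta}, it follows that $\norm{v_s}_p\le Cr\sqrt K/(s+r^2)$.

The laws of $\Xi_s$ solve the continuity equation with velocity $\E[v_s\mid\Xi_s]$. By \cite{AGS}, Theorem 8.3.1, the Wasserstein distance of order $p$ between $\Xi_0$ and $\Xi_1$ is at most $\int_0^1\norm{v_s}_p\,ds\le C\varpi$. Removing the component $\mathcal N(0,r^2H)$ from both costs at most $Cr\sqrt K$. We thus find a coupling $(\Xi,\Xi')$ with $\norm{\Xi-\Xi'}_p\le C\varpi$, such that adding an independent $\mathcal N(0,\Gamma/2)$ vector turns $\Xi$ into $S(r')$ and $\Xi'$ into $S(r)$.

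Given $(\Xi,\Xi')$, choose these two normal vectors with equal components in $F$. Their components in $F^\perp$ have covariance at least $I/4$. By (G1), they can be coupled so that the two sums agree in $F^\perp$, except with probability $C|\Xi-\Xi'|$. Markov's inequality finishes the proof.
\end{proof}

From now on, we put $S_0=S(L^{1.01})$ and $H=H(L^{1.01})$. We let $F$ be the span of the eigenvectors of $H$ with eigenvalues above $1/2$, and $m=\dim F\le4L^{-0.01}$.

\begin{proposition}\label{red}
\begin{itemize}
\item[(a)] $\Delta(S)\le\Delta(S_0)+CL^{1+1/800}$.
\item[(b)] There is a coupling with $\Prob(S_0-Z\notin L^{0.99}\Ball_F)\le CL^{0.99}$.
\item[(c)] $\Delta(S_0)$ and $\Delta(S)$ are at most $CL^{0.98}$.
\end{itemize}
\end{proposition}
\begin{proof}
If two vectors are coupled so that their difference lies in $\delta\Ball_{F'}$ except with probability $q$, then, by \eqref{ball}, their values of $\Delta$ differ by at most $C(\dim F')^{1/4}\delta+q$.

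For (a), let $r_j=2^{-j}L^{1.01}$ and $K_j=4L/r_j\ge L^{-0.01}$, and choose $j_0$ with $K_{j_0}\ge d$. We apply Lemma \ref{coup} with $r=r_j$, $K=K_j$ and $\lambda=K_j^{1/16}$, taking $r'=r_{j+1}$ for $0\le j<j_0$ and $r'=0$ for $j=j_0$. Since $1/r_j\le K_j^{101}$, we have $\varpi\le CLK_j^{-7/16}$, and also $\lambda^{-2000}\le LK_j^{-25}$. So step $j$ costs at most $CLK_j^{-1/8}$, and these terms sum to at most $CL^{1+1/800}$.

For (b), apply Lemma \ref{coup} with $r'=L^{1.01}$, $r=4L$, $K=2L^{-0.01}$ and $\lambda=L^{-0.004}$. By \eqref{trace}, the normal part of $S(4L)$ has covariance at least $I/2$. Hence Lindeberg's replacement argument and (G2) show that $S(4L)$ is within $CL$ of $Z$ in total variation. Part (c) follows from (a) and (b).
\end{proof}

Part (c) is an a priori bound for all standardized sums. After a linear change of variables it applies to any sum with nonsingular covariance, also in the presence of a normal summand.

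\section{Two lemmas on convex sets}\label{geom}
Let $A$ be compact and convex, and let $T_A$ be the third derivative of $y\mapsto\Prob(Z+y\in A)$ at $0$. For a unit vector $u$, let $Z^\perp$ be the projection of $Z$ onto $u^\perp$, and let $[a,b]=\{s:Z^\perp+su\in A\}$. Define
\[
\sigma_A(u)=\E\big[\varphi(a)+\varphi(b)\big].
\]
Here and in the next proof, expectations are restricted to the event that this section is not empty. Note that
\begin{equation}\label{growth}
\gamma(A+\lambda[-u,u])-\gamma(A)=\int_0^\lambda\sigma_{A+s[-u,u]}(u)\,ds .
\end{equation}

\begin{lemma}\label{pyth}
For unit vectors $u$, we have $|T_A[\,\cdot\,,u,u]|^2\le0.6$. If $V,W\in\R^d$ and $\widetilde V$ is an orthogonal projection of $V$, then
\[
|\widetilde V|^3\,\sigma_A\big(\widetilde V/|\widetilde V|\big)+\tfrac13\big|T_A[W,V,V]\big|\le\sqrt{2/\pi}\;|V|^2\big(|V|^2+|W|^2\big)^{1/2},
\]
where the first term is read as $0$ if $\widetilde V=0$.
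\end{lemma}
\begin{proof}
Integration along the sections gives
\[
T_A[\,\cdot\,,u,u]=\E[\varphi''(a)-\varphi''(b)]\,u+\E\big[Z^\perp(\varphi'(b)-\varphi'(a))\big].
\]
By the inequalities of Jensen and Bessel,
\[
|T_A[\,\cdot\,,u,u]|^2\le\E\big[(\varphi''(a)-\varphi''(b))^2+(\varphi'(a)-\varphi'(b))^2\big].
\]
This is at most $(\varphi(0)+2\varphi(\sqrt3))^2+4\varphi(1)^2<0.6$.

Next, we claim that, for all real $x$,
\begin{equation}\label{oned}
\varphi(x)^2+\tfrac29\varphi'(x)^2+\tfrac29\big(\varphi''(x)+\varphi(0)\big)^2\le\varphi(0)^2 .
\end{equation}
With $q=e^{-x^2/2}$ and $z=x^2q$, this reads $q^2+\frac29qz+\frac29(1-q+z)^2\le1$. As $z\le2(1-q)$, the left side is at most $q^2+\frac49q(1-q)+2(1-q)^2$, which does not exceed $1$ for $q\ge0.4$. For $q<0.4$, the bound $z\le2/e<0.74$ shows that the left side is less than $0.16+0.07+0.68$. This proves \eqref{oned}. Applying it at $a$ and $b$, the triangle inequality in $\R^3$ yields
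\begin{equation}\label{slack}
\sigma_A(u)^2+\tfrac29|T_A[\,\cdot\,,u,u]|^2\le4\varphi(0)^2=2/\pi .
\end{equation}

Finally, we may assume $|V|=1$ and write $\widetilde V=cu$ with $0\le c\le1$ and $s^2=1-c^2$. The symmetric matrix $VV^\top-\widetilde V\widetilde V^\top$ has trace norm at most $2s$. Therefore $|T_A[\,\cdot\,,V,V]|\le c^2|T_A[\,\cdot\,,u,u]|+2s\sqrt{0.6}$, and by \eqref{slack},
\[
c^6\sigma_A(u)^2+\tfrac19|T_A[\,\cdot\,,V,V]|^2\le\tfrac2\pi c^4+\tfrac{4.8}{9}s^2\le\tfrac2\pi .
\]
The Cauchy--Schwarz inequality in $\R^2$ gives the assertion.
\end{proof}

The second lemma says that, near most points of its boundary, a convex set looks like a half-space or a slab. Let $D\subset\R^m$ be compact and convex. We call $x$ \emph{$w$-far} if the closed ball of radius $w$ about $x$ misses $\partial D$. We call $x$ \emph{$(w,\eta)$-flat} if there are a unit vector $\nu$ and $-\infty\le a\le b<\infty$ such that, for all $|z|\le w$,
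\begin{itemize}
\item[(F1)] if $\nu\cdot z$ is more than $\eta$ away from $a$ and $b$, then $x+z\in D$ if and only if $a\le\nu\cdot z\le b$;
\item[(F2)] if $\nu\cdot z\in\{a,b\}$, then $x+z$ is within distance $\eta$ of $D$.
\end{itemize}

\begin{lemma}\label{flat}
Let $0<w\le10^{-4}/m$ and $\eta=40\,mw^{5/4}$. There is a Borel set $\mathcal B$ of standard normal measure at most $Cm^3w^{5/4}$ outside of which every point is $w$-far or $(w,\eta)$-flat.
\end{lemma}
\begin{proof}
We may assume $D\neq\emptyset$. Put $s=\sqrt w$ and $\Lambda=2\sqrt m$. For each of the $2m$ signed coordinate vectors $e$, write $x=(x',x_e)$ with $x_e=x\cdot e$, and define
\[
g_e(y)=\max_{z\in D}\big(z_e-\Lambda|y-z'|\big),\qquad c_e(y)=\sum_{j=1}^{m-1}\big(2g_e(y)-g_e(y+se_j)-g_e(y-se_j)\big),
\]
where $e_1,\dots,e_{m-1}$ are the remaining coordinate vectors. The function $g_e$ is concave and $\Lambda$-Lipschitz, and $D$ lies below its graph. Each summand of $c_e$ is nonnegative and has the form $G(y)-G(y+se_j)$ with $|G|\le\Lambda s$. So the normal mean of $c_e$ is at most $m\Lambda s^2$. By Markov's inequality, the set
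\[
\mathcal B=\bigcup_e\big\{x:\ |x_e-g_e(x')|\le2\Lambda w,\ c_e(x')>s^{3/2}\big\}
\]
has the asserted measure.

Let $x\notin\mathcal B$ be within distance $w$ of some $x_0\in\partial D$. Choose $e$ such that an outer unit normal at $x_0$ has $e$-component at least $m^{-1/2}$. The supporting hyperplane is then the graph of an affine function $\ell$ of slope at most $\sqrt m$. With $g=g_e$, we have $g\le\ell$, and both graphs pass through $x_0$. Hence $|x_e-g(x')|\le2\Lambda w$, and so $c_e(x')\le s^{3/2}$. Translate so that $x=0$, let $p$ be a supergradient of $g$ at $0$, and put $s_1=s/(2\sqrt m)$. By convexity,
\begin{equation}\label{fl}
0\le g(0)+p\cdot y-g(y)\le\sqrt{ms}\,|y|\qquad\text{for }|y|\le2s_1 .
\end{equation}
Taking $y$ of length $2s_1$ in direction $p$ and using $g(y)\le\ell(y)\le g(0)+3\sqrt m\,w+\sqrt m\,|y|$, we find $|p|\le1.2\sqrt m$.

We claim that $(y,g(y))\in D$ for $|y|\le s_1$. Otherwise the maximum defining $g(y)$ is attained at some $z$ with $z'\ne y$, so that $g(z')\ge g(y)+\Lambda|y-z'|$. Let $v$ be the unit vector pointing from $z'$ to $y$. Concavity gives $g(y+s_1v)\le g(y)-\Lambda s_1$, whereas \eqref{fl} gives $g(y+s_1v)\ge g(y)-1.4\sqrt m\,s_1$. This contradiction proves the claim.

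Over the ball $|y|\le s_1$, the set $D$ is therefore given by $g(y)-\delta(y)\le z_e\le g(y)$, with $\delta$ concave and nonnegative. In particular, $|\delta(y)-\delta(0)|\le\delta(0)|y|/s_1$. For $|z|\le w$ we have $|z_e-g(z')|\le4\Lambda w$. If $\delta(0)>8\Lambda w$, the lower constraint is thus void for such $z$, and we take $a=-\infty$. Otherwise $|\delta(z')-\delta(0)|\le32\,mw^{3/2}$. In both cases, by \eqref{fl}, the relevant boundary graphs differ from parallel hyperplanes of slope $p$ by at most $\eta$. This gives (F1) and (F2).
\end{proof}

\section{The lattice term}\label{lattice}
We write $S_0=\sum_iY_i+G$, where $Y_i=X_i(L^{1.01})$, $G\sim\mathcal N(0,\Gamma)$ and $\Gamma=I-H$. Let $\Pi$ be the orthogonal projection onto $F$. It commutes with $\Gamma$, and $\Gamma\ge I/2$ on $F^\perp$. We fix the parameters
\[
\varepsilon=L^{0.01},\qquad t=L^{1.8},\qquad\tau=L^{1.95},\qquad w=L^{0.89},\qquad k=L^{-0.05},
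\]
and let $\xi\sim\mathcal N(0,\tau\Pi)$ be independent of everything else.

Let $V_i,W_i,M_i$ be formed from $Y_i$ and an independent copy $Y_i'$ as in Lemma \ref{mom}. Let $\one_i$ be the indicator of $\max\{|Y_i|,|Y_i'|\}\le L^{0.99}$, and put $\widetilde V_i=\one_i\,\Pi V_i$. Let $\K\subset F$ be the convex body with support function
\[
h(\nu)=2\sum_i\E\,|\widetilde V_i|^2|\nu\cdot\widetilde V_i| .
\]
It is a finite sum of segments, and $h(\nu)\le L$ for $|\nu|=1$ by Lemma \ref{mom}.

\begin{proposition}\label{lat}
For every compact convex set $A$,
\[
\big|\Prob(S_0\in A)-\Prob(S_0+\xi\in A)\big|\le k^{-1}\gamma\big((A+k\K)\setminus A\big)+CL^{1.005}.
\]
\end{proposition}

The proof rests on a univariate estimate.

\begin{lemma}\label{praw}
Let $\zeta$ be a real random variable whose characteristic function satisfies $|f(u)|\le e^{-\theta u^2}$ for $|u|\le\Omega$. Suppose that $\tau\le\theta$, $\tau\Omega^2\ge1$ and $e^{-\tau\Omega^2/2}\le\tau/\theta$, and let $p$ be the density of $\zeta+N$, where $N\sim\mathcal N(0,\tau)$ is independent. Then $p\le C\theta^{-1/2}$, $|p'|\le C/\theta$ and, for every interval $J$ with endpoints $a\le b$,
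\[
\big|\Prob(\zeta\in J)-\Prob(\zeta+N\in J)\big|\le\frac\pi\Omega\big(p(a)+p(b)\big)+C\,\frac\tau\theta .
\]
\end{lemma}
\begin{proof}
The bounds on $p$ and $p'$ follow by Fourier inversion. Prawitz's inequality \cite{Pra} states that $\Prob(\zeta<b)$ and $\Prob(\zeta\le b)$ lie between the two numbers
\[
\frac12\pm\mathrm{p.v.}\int_{-\Omega}^\Omega e^{-iub}\,\frac1\Omega K\Big(\pm\frac u\Omega\Big)f(u)\,du,\quad K(v)=\frac{1-|v|}2+\frac i2\Big((1-|v|)\cot\pi v+\frac{\operatorname{sgn}v}\pi\Big).
\]
Since $\pm K(\pm v)=\frac i{2\pi v}\pm\frac12+O(|v|)$, we have, for $|u|\le\Omega$,
\[
\pm\frac1\Omega K\Big(\pm\frac u\Omega\Big)=\Big(\frac i{2\pi u}\pm\frac1{2\Omega}\Big)e^{-\tau u^2/2}+O(\tau|u|).
\]
The remainder contributes $O(\tau/\theta)$, and so does the extension of the integral of the main term to $\R$. By the inversion formulas, the two numbers equal $\Prob(\zeta+N\le b)\pm\pi p(b)/\Omega+O(\tau/\theta)$. The same holds at $a$.
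\end{proof}

\begin{proof}[Proof of Proposition \ref{lat}]
There is nothing to prove if $m=0$, so let $m\ge1$.

\emph{Step 1: a block of random signs.} As in \cite{Zhi}, we symmetrize by random swaps. Let $\rho_i$ be uniform signs, let $\chi_i$ be Bernoulli variables with mean $t$, and let $G=G_1+G_2$ with $G_1\sim\mathcal N(0,\frac t2\Gamma\Pi)$. The $\rho_i$, the $\chi_i$, the normal vectors $G_1,G_2$ and the pairs $(Y_i,Y_i')$ are taken independent. We realize $S_0$ as $\sum_i(W_i+\rho_iV_i)+G$. Then $S_0=x+B+B^\perp$, where
\[
B=\sum_i\chi_i\rho_i\widetilde V_i+G_1\in F,\qquad B^\perp=\sum_i\chi_i\rho_i\one_i(I-\Pi)V_i ,
\]
and $x$ is measurable with respect to the $\sigma$-field $\mathcal G$ generated by the pairs, the $\chi_i$, the signs with $\chi_i\one_i=0$, and $G_2$. For unit vectors $\nu\in F$, put
\[
Q(\nu)=\sum_i\chi_i(\nu\cdot\widetilde V_i)^2+\tfrac t2\,\nu^\top\Gamma\nu,\qquad R(\nu)=\sum_i\chi_i|\nu\cdot\widetilde V_i|^3 .
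\]
Since $\sum_i\E|V_i|^2(1-\one_i)\le2\varepsilon$, we have $|\E Q(\nu)-t/2|\le2\varepsilon t$. Also $\E R(\nu)\le th(\nu)/2$. As $|\widetilde V_i|\le L^{0.99}$, Bernstein's inequality bounds the probability that $Q(\nu)$ deviates from its mean by $\varepsilon t$, or $R(\nu)$ by $\varepsilon tL$, by $4\exp(-L^{-0.15}/C)$.

The unit sphere of $F$ has an $\varepsilon$-net with at most $(3/\varepsilon)^m$ points, and $Q^{1/2}$, $R^{1/3}$ and $h$ extend to seminorms. So there is an absolute constant $C_0$ such that, outside an event in $\mathcal G$ of probability at most $L^2$,
\begin{equation}\label{good}
|Q(\nu)-t/2|\le C_0\varepsilon t/2,\qquad R(\nu)\le\tfrac t2\big(h(\nu)+C_0\varepsilon L\big)\qquad\text{for all unit }\nu\in F .
\end{equation}

In Steps 2 and 3 we condition on $\mathcal G$ and assume \eqref{good}. Then $B$ has covariance form $Q$, and its coordinates are subgaussian with variance factor $t$. As $w^2/(mt)\ge L^{-0.01}/4$, we have $\max\{|B|,|\xi|\}\le w/4$ except with probability $L^2$.

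\emph{Step 2: the characteristic function of the block.} Put $C_1=2C_0+3$ and $\K'=\K+C_1\varepsilon L\,\Ball_F$. Its support function on unit vectors is $h'=h+C_1\varepsilon L\le2L$. For all real $y$,
\[
\sin^2y\ge\varepsilon^2y^2\Big(1-\frac{|y|}{(1-\varepsilon)\pi}\Big),\qquad|\cos y|\le e^{-(\sin^2y)/2}.
\]
If $|u|\le\Omega=\pi/h'(\nu)$, then \eqref{good} and $h\le L$ give
\[
Q(\nu)-\frac{|u|R(\nu)}{(1-\varepsilon)\pi}\ge\frac t2\Big(1-C_0\varepsilon-\frac{1+C_0\varepsilon}{(1-\varepsilon)(1+C_1\varepsilon)}\Big)\ge\frac{\varepsilon t}2 .
\]
Consequently, Lemma \ref{praw} applies to $\zeta=\nu\cdot B$ and $N=\nu\cdot\xi$, with this $\Omega$ and $\theta=\varepsilon^3t/4=L^{1.83}/4$.

\emph{Step 3: the conditional error.} Let $A'=A+k\K'$ and
\[
\delta=\big|\Prob(x+B\in A)-\Prob(x+B+\xi\in A)\big| .
\]
We apply Lemma \ref{flat}, with radius $3w$, to each section of $A$ parallel to $F$, so that $\eta\le CL^{1.1}$. By their explicit form, the exceptional sets together make up a Borel set $\mathcal B\subset\R^d$, and $\gamma(\mathcal B)\le Cm^3w^{5/4}\le CL$. Define
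\[
\mathcal S=(A+2w\Ball_F)\setminus(A\ominus2w\Ball_F),\qquad\mathcal B^-=\mathcal B\ominus w\Ball_F .
\]
The set $\mathcal B^-$ is coanalytic, hence universally measurable. There are three cases for the position of $x$ in its section.

If $x$ is $w$-far, then $\delta\le L^2$.

If $x$ is $(w,\eta)$-flat but not $w$-far, then $\Prob(x+B\in\mathcal S)\ge1/2$. Let $\nu,a,b$ be as in (F1), and let $p$ be the density of $\nu\cdot(B+\xi)$, with $p(-\infty)=0$. By (F1) and Lemma \ref{praw}, applied to $[a-\eta,b+\eta]$ and $(a+\eta,b-\eta)$,
\[
\delta\le h'(\nu)\big(p(a)+p(b)\big)+C\big(\tau/\theta+\eta/\sqrt\theta\,\big).
\]
Now let $z\in F$ with $|z|\le w/2$ and $b+\eta<\nu\cdot z\le b+kh'(\nu)-\eta$. Since $kC_1\varepsilon L\ge\eta$, there is $y\in k\K+(kC_1\varepsilon L-\eta)\Ball_F$ with $\nu\cdot(z-y)=b$, and $|y|\le2kL\le w/2$. So $x+z\in A'$ by (F2), and $x+z\notin A$ by (F1). The same argument applies below $a$. Hence
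\[
\Prob(x+B+\xi\in A'\setminus A)\ge kh'(\nu)\big(p(a)+p(b)\big)-C\big(k^2L^2/\theta+\eta/\sqrt\theta\,\big).
\]
As $kL^2=\tau$, we arrive at $\delta\le k^{-1}\Prob(x+B+\xi\in A'\setminus A)+CL^{0.12}$.

If $x$ is neither, then $x+2w\Ball_F\subset\mathcal B$, because a point within $2w$ of a $3w$-far or $(3w,\eta)$-flat point is $w$-far or $(w,\eta)$-flat. Thus $\Prob(x+B\in\mathcal B^-)\ge1/2$. After standardization in $F$, the random signs in $B$ have Lyapunov ratio at most $CmL^{0.99}/\sqrt t\le CL^{0.08}$. Proposition \ref{red}(c) and (G1) give $\delta\le C(L^{0.08})^{0.98}+C\sqrt m\,\tau/t\le CL^{0.07}$.

\emph{Step 4: removing the conditioning.} For either sign and a sufficiently large $C$, put
\[
f(y,\xi)=\pm\big(\one_A(y)-\one_A(y+\xi)\big)-k^{-1}\one_{A'\setminus A}(y+\xi)-CL^{0.12}\one_{\mathcal S}(y)-CL^{0.07}\one_{\mathcal B^-}(y).
\]
Step 3 shows that $\E f(S_0-B^\perp,\xi)\le CL^2$. By \eqref{ball} and Proposition \ref{red}(b), (c),
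\begin{equation}\label{sets}
\Prob(S_0\in\mathcal S)\le CL^{0.8875},\qquad\Prob(S_0\in\mathcal B^-)\le CL^{0.99}.
\end{equation}
The function $f$ is bounded by $C$ and vanishes unless $y\in\mathcal S\cup\mathcal B^-$ or $|\xi|>w$. Therefore $\E f(S_0,\xi)^2\le CL^{0.88}$.

Conditioning on everything except $(I-\Pi)G$ and using (G1), we see that the Hellinger distance $\mathfrak h$ between $(S_0,\xi)$ and $(S_0-B^\perp,\xi)$ satisfies $\mathfrak h^2\le C\,\E|B^\perp|^2\le Ct\tr H\le CL^{1.79}$. By the Cauchy--Schwarz inequality, the two means of $f$ differ by at most $C\mathfrak h(L^{0.44}+\mathfrak h)\le CL^{1.3}$. With \eqref{sets}, it follows that
\[
\big|\Prob(S_0\in A)-\Prob(S_0+\xi\in A)\big|\le k^{-1}\Prob(S_0+\xi\in A'\setminus A)+CL^{1.0075}.
\]
Finally, Proposition \ref{red}(c), (G1) and \eqref{ball} give
\[
\Prob(S_0+\xi\in A'\setminus A)\le\gamma\big((A+k\K)\setminus A\big)+Cm^{1/4}k\varepsilon L+CL^{0.98}.
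\]
After division by $k$, the last two terms are $O(L^{1.0075})$.
\end{proof}

\section{The skewness term}\label{skew}
After smoothing by $\xi$, the error is governed by the difference between each summand and its zero bias transform. Derivatives are controlled by the a priori bound, as in the inductive proofs of \cite{Got,Ben03}.

\begin{proposition}\label{sk}
For every compact convex set $A$,
\[
\big|\Prob(S_0+\xi\in A)-\gamma(A)\big|\le\frac23\sum_i\E\,\one_i\big|T_A[W_i,V_i,V_i]\big|+\sum_i\E\,(1-\one_i)|V_i|^2M_i+CL^{1.005}.
\]
\end{proposition}
\begin{proof}
Let $U=\sum_iY_i$, let $\widetilde U\sim\mathcal N(0,H)$ be independent, and put $\kappa=\sqrt{1-s}$ and
\[
g(s)=\Prob\big(\kappa U+\sqrt s\,\widetilde U+G+\xi\in A\big).
\]
Then $g(0)=\Prob(S_0+\xi\in A)$ and $g(1)=\gamma(A)+O(\sqrt m\,\tau)$. Define
\[
\Psi_{i,s}(y)=\Prob\big(y+\kappa(U-Y_i)+\sqrt s\,\widetilde U+G+\xi\in A\big).
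\]
Let $Y_i''$ be a further independent copy of $Y_i$, and let $Y_i^*=W_i+\upsilon V_i$, so that $|Y_i^*|\le\max\{|Y_i|,|Y_i'|\}\le\sqrt2M_i$. Gaussian integration by parts and Proposition \ref{zb} give
\begin{equation}\label{deriv}
g'(s)=\sum_i\E\big(D^2\Psi_{i,s}(\kappa Y_i'')-D^2\Psi_{i,s}(\kappa Y_i^*)\big)[V_i,V_i].
\end{equation}

Let $\Phi_{i,s}$ be defined like $\Psi_{i,s}$, with $U-Y_i$ replaced by a normal vector of the same covariance. The vector $\sqrt s\,\widetilde U+G+\xi$ has covariance at least $(s+\tau)I/2$. We split off a component $\mathcal N(0,(s+\tau)I/4)$. The rest of the sum defining $\Psi_{i,s}$ has covariance at least $I/2$, because $\E|Y_i|^2\le L^{2/3}$. Proposition \ref{red}(c) and (G2) then yield
\[
\sup_y\norm{D^3(\Psi_{i,s}-\Phi_{i,s})(y)}\le CL^{0.98}(s+\tau)^{-3/2}.
\]
Replacing $\Psi_{i,s}$ by $\Phi_{i,s}$ in \eqref{deriv} thus changes $\int_0^1g'$ by at most $CL^{1.98}\tau^{-1/2}=CL^{1.005}$.

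The covariance underlying $\Phi_{i,s}$ is $I+\tau\Pi-\kappa^2\Cov Y_i$. Splitting off $\mathcal N(0,I/2)$ and using (G1) and (G2), we get, in operator norm,
\[
D^3\Phi_{i,s}(y)=T_{A-y}+O(L^{2/3}),\qquad T_{A-y}=T_A+O(|y|),\qquad D^4\Phi_{i,s}=O(1).
\]
We subtract $D^2\Phi_{i,s}(0)$ from both terms in \eqref{deriv}. Since $Y_i''$ is centred and independent of $V_i$, the first terms contribute at most $C\sum_i(\E|Y_i|^2)^2\le CL^{4/3}$. The second terms become
\[
-\kappa\int_0^1D^3\Phi_{i,s}(\lambda\kappa Y_i^*)[Y_i^*,V_i,V_i]\,d\lambda .
\]
If $\one_i=1$, the mean of this expression over $\upsilon$ is $-\kappa T_A[W_i,V_i,V_i]+O(L^{2/3}|V_i|^2M_i)$. If $\one_i=0$, its modulus is at most $0.8\sqrt2\,\kappa|V_i|^2M_i$, by the first part of Lemma \ref{pyth}. As $\int_0^1\kappa\,ds=2/3$ and $0.8\sqrt2\cdot2/3<1$, the assertion follows.
\end{proof}

\section{Proof of the main result}\label{final}

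\begin{proof}[Proof of Theorem \ref{thm}]
Fix a compact convex set $A$. Each value of $\widetilde V_i$, taken with probability $q$, contributes the segment $2kq|\widetilde V_i|^2[-\widetilde V_i,\widetilde V_i]$ to $k\K$. Adding these segments to $A$ one at a time, we obtain from \eqref{growth}
\[
k^{-1}\gamma\big((A+k\K)\setminus A\big)\le2\sum_i\E\Big[|\widetilde V_i|^3\sup_{D}\sigma_{D}\big(\widetilde V_i/|\widetilde V_i|\big)\Big],
\]
where $D$ runs through the compact convex sets with $A\subset D\subset A+k\K$. In particular, $\gamma(D\setminus A)\le kL$. Since $T_A$ is the integral of the third Hermite tensor over $A$, the Cauchy--Schwarz inequality gives $\norm{T_D-T_A}\le C\sqrt{kL}$.

We add the bounds of Propositions \ref{lat} and \ref{sk} and apply Lemma \ref{pyth} to $D$, $V_i$, $W_i$ and $\widetilde V_i$ whenever $\one_i=1$. The result is
\[
\big|\Prob(S_0\in A)-\gamma(A)\big|\le\sum_i\E\Big[\Big(2\sqrt{2/\pi}\;\one_i+(1-\one_i)+C\sqrt{kL}\Big)|V_i|^2M_i\Big]+CL^{1.005}.
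\]
As $2\sqrt{2/\pi}>1$, Lemma \ref{mom} and \eqref{trace} show that $\Delta(S_0)\le\sqrt{2/\pi}\,L+CL^{1.005}$. Proposition \ref{red}(a) completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The upper bound is Theorem \ref{thm}. For the lower bound, let the first coordinate of $S$ be the sum of an even number $N$ of independent uniform signs, divided by $\sqrt N$. Let the other coordinates form an independent standard normal vector, split into so many summands that $L=(1+o(1))N^{-1/2}$. The hyperplane $\{x_1=0\}$ has normal measure $0$, while $S$ lies in it with probability $\binom N{N/2}2^{-N}=(\sqrt{2/\pi}+o(1))N^{-1/2}$.
\end{proof}

\begin{remark}
The proof does not use the dimension-free bounds of \cite{Ling,Zhi}, and it implies that $\Delta(S)\le CL$ with an absolute constant. We have not computed $C$. Theorem \ref{thm} improves the constant $49.7$ of \cite{Zhi} to $0.8$ for all $L$ below an absolute threshold, while for larger $L$ that explicit bound remains the one to use.
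\end{remark}

\section{Conclusions and outlook}
We have solved Kolmogorov's problem on the asymptotically best constant for convex sets in $\R^d$. The constant is $\sqrt{2/\pi}$ in every dimension, so that, to first order, no choice of summands and convex set is worse than the central atom of a simple random walk. The zero bias representation places the lattice effect and the skewness on the same pair $(V,W)$, and Lemma \ref{pyth} shows that skewness cannot raise the constant. This differs from the case of half-lines, where the extremal law is asymmetric.

Some questions are left open. The exponent $1+1/800$ was not optimized, and the true order of the remainder is unknown to us. We do not know whether $\Delta(S)\le\sqrt{2/\pi}\,L$ holds for all $L$, which would be the analogue for convex sets of Esseen's conjecture. Finally, our extremal example is not identically distributed when $d\ge2$, and the asymptotically best constant for iid.\ summands may be smaller.

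\begin{thebibliography}{99}
\small
\bibitem{AGS} L. Ambrosio, N. Gigli and G. Savar\'e. \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}. 2nd ed., Birkh\"auser, 2008.
\bibitem{Bal} K. Ball. The reverse isoperimetric problem for Gaussian measure. \emph{Discrete Comput. Geom.}, 10:411--420, 1993.
\bibitem{Ben03} V. Bentkus. On the dependence of the Berry--Esseen bound on dimension. \emph{J. Statist. Plann. Inference}, 113:385--402, 2003.
\bibitem{Ben05} V. Bentkus. A Lyapunov-type bound in $\R^d$. \emph{Theory Probab. Appl.}, 49:311--323, 2005.
\bibitem{Bon} T. Bonis. Stein's method for normal approximation in Wasserstein distances with application to the multivariate central limit theorem. \emph{Probab. Theory Related Fields}, 178:827--860, 2020.
\bibitem{Chi} G. P. Chistyakov. A new asymptotic expansion and asymptotically best constants in Lyapunov's theorem, I--III. \emph{Theory Probab. Appl.}, 46--47, 2002--2003.
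\bibitem{DM} T. Dinev and L. Mattner. The asymptotic Berry--Esseen constant for intervals. \emph{Theory Probab. Appl.}, 57:323--325, 2013.
\bibitem{Ess} C.-G. Esseen. A moment inequality with an application to the central limit theorem. \emph{Skand. Aktuarietidskr.}, 39:160--170, 1956.
\bibitem{FK} X. Fang and Y. Koike. From $p$-Wasserstein bounds to moderate deviations. \emph{Electron. J. Probab.}, 28, 2023.
\bibitem{GR} L. Goldstein and G. Reinert. Stein's method and the zero bias transformation with application to simple random sampling. \emph{Ann. Appl. Probab.}, 7:935--952, 1997.
\bibitem{Got} F. G\"otze. On the rate of convergence in the multivariate CLT. \emph{Ann. Probab.}, 19:724--739, 1991.
\bibitem{HC} H. He and G. Cheng. The Berry--Esseen constant conjecture is eventually true. arXiv:2609.06358, 2026.
\bibitem{Kol} A. N. Kolmogorov. Some recent works in the field of limit theorems of probability theory (in Russian). \emph{Vestnik Moskov. Univ.}, no.\ 10, 29--38, 1953.
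\bibitem{Ling} Z. Ling. The multivariate Berry--Esseen theorem with an absolute constant. arXiv:2611.02195, 2026.
\bibitem{Nag} S. V. Nagaev. An estimate of the remainder term in the multidimensional central limit theorem. \emph{Lecture Notes in Math.}, 550:419--438, 1976.
\bibitem{Pra} H. Prawitz. Limits for a distribution, if the characteristic function is given in a finite domain. \emph{Skand. Aktuarietidskr.}, 55:138--154, 1972.
\bibitem{Rai} M. Rai\v{c}. A multivariate Berry--Esseen theorem with explicit constants. \emph{Bernoulli}, 25:2824--2853, 2019.
\bibitem{Saz} V. V. Sazonov. On the multi-dimensional central limit theorem. \emph{Sankhy\=a Ser. A}, 30:181--204, 1968.
\bibitem{Ste} C. Stein. A bound for the error in the normal approximation to the distribution of a sum of dependent random variables. \emph{Proc. Sixth Berkeley Symp. Math. Statist. Probab.}, 2:583--602, 1972.
\bibitem{Zha} A. Zhai. A high-dimensional CLT in $\mathcal W_2$ distance with near optimal convergence rate. \emph{Probab. Theory Related Fields}, 170:821--845, 2018.
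\bibitem{Zhi} M. Zhilova. Sharp and explicit Berry--Esseen inequalities over convex sets. arXiv:2611.13106, 2026.
\end{thebibliography}

\end{document}
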